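\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\spn}[1]{\langle #1\rangle}
\begin{document}
\title{On the existence and the minimum number of ordinary curves of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subseteq\R^2$ be a finite set lying on no curve of degree $d$. A curve of degree $d$ is ordinary if it has exactly $d(d+3)/2$ points of $A$ and these points determine it. We prove that an ordinary curve always exists, which settles a conjecture of Wiseman and Wilson for all degrees and for sets of all sizes. We also prove that if $d\geq 2$ and $|A|$ is large in terms of $d$, then there are at least
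\[
\binom{|A|-\binom{d+1}{2}}{d}
\]
ordinary curves. This bound is attained, and we describe all the sets attaining it.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $d$ is a positive integer and $N:=d(d+3)/2$. A \emph{curve of degree $d$} in $\R^2$ is the zero set of a real polynomial of degree $d$. Given a finite set $A\subseteq\R^2$, such a curve $C$ is \emph{determined by $A$} if no other curve of degree $d$ contains $C\cap A$. This forces $|C\cap A|\geq N$, and if equality holds, then $C$ is \emph{ordinary}. The family of ordinary curves of degree $d$ is denoted by $\Oc_d(A)$.

The Sylvester--Gallai theorem says that $\Oc_1(A)\neq\emptyset$ unless $A$ is collinear, and Green and Tao \cite{GT} showed that $|\Oc_1(A)|\geq |A|/2$ for large noncollinear $A$. In 1988, Wiseman and Wilson \cite{WW} proved the case $d=2$ of the next statement and proposed the general one.

\begin{con}\label{WW}
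If a finite set $A\subseteq\R^2$ lies on no curve of degree $d$, then $\Oc_d(A)\neq\emptyset$.
\end{con}

For $d=3$ and $|A|\geq250$, Cohen and de Zeeuw \cite{CZ} found a cubic with exactly nine points of $A$, which however need not be determined by them. On the quantitative side, Boys, Valculescu and de Zeeuw treated conics.

\begin{thm}\label{BVZ}
Let $\eps>0$. If a finite set $A\subseteq \R^2$ lies on no conic and has at most $(1-\eps)|A|$ points on each line, then $|\Oc_2(A)|=\Omega_\eps(|A|^4)$.
\end{thm}
\begin{proof} See \cite[Thm. 1.1]{BVZ}. \end{proof}

In arbitrary degree, Huicochea obtained a bound for curves which may have about three times as many points as an ordinary one.

\begin{thm}\label{Hu}
If a sufficiently large finite set $A\subseteq \R^2$ lies on no curve of degree $d$, then it determines $\Omega_d(|A|^d)$ curves of degree $d$ with at most $\frac{3d^2-3d+4}{2}$ points of $A$ each.
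\end{thm}
\begin{proof} See \cite[Thm. 1.5]{Hu}. \end{proof}

He also proved Conjecture \ref{WW} for large sets in which every $N$ points lie on a single curve of degree $d$, see \cite[Thm. 1.7]{Hu}. Our first result is the whole conjecture.

\begin{thm}\label{M1}
Conjecture \ref{WW} is true for every $d\geq1$.
\end{thm}

Our second result replaces $\frac{3d^2-3d+4}{2}$ in Theorem \ref{Hu} by the least possible value $N$, and $\Omega_d(|A|^d)$ by the exact minimum. The extremal sets are those constructed in \cite[Thm. 1.6]{Hu}.

\begin{thm}\label{M2}
For each $d\geq2$ there is $c_1=c_1(d)$ such that every finite $A\subseteq\R^2$ with $|A|>c_1$ which lies on no curve of degree $d$ satisfies
\[
|\Oc_d(A)|\geq\binom{|A|-\binom{d+1}{2}}{d}.
\]
Equality holds if and only if some line misses exactly $\binom{d+1}{2}$ points of $A$.
\end{thm}

We do not compute $c_1$, and we do not know whether the assumption $|A|>c_1$ can be dropped. Theorem \ref{M2} is deduced from the following stability result, whose first part extends Theorem \ref{BVZ} to higher degrees.

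\begin{thm}\label{M3}
For each $d\geq3$ and $\eps>0$ there are $c_2,c_3>0$ such that the following holds for every finite $A\subseteq\R^2$ lying on no curve of degree $d$.
\begin{enumerate}
\item[i)] If each line has at most $(1-\eps)|A|$ points of $A$, then $|\Oc_d(A)|\geq c_2|A|^{2d}$.
\item[ii)] If each curve of degree at most $c_3$ has at most $(1-\eps)|A|$ points of $A$, then $|\Oc_d(A)|\geq c_2|A|^{N}$.
\end{enumerate}
\end{thm}

Both exponents are optimal. For i), put all but $\binom d2$ of the points on a circle. For ii), note that $|\Oc_d(A)|\leq\binom{|A|}{N}$.

The proofs rest on the following ideas.
\begin{enumerate}
\item[i)] The Veronese map turns ordinary curves into hyperplanes which meet a set of vectors in an independent set. Such hyperplanes need not exist, as Motzkin's example of points on two skew lines shows \cite{Mo}. We prove that they do exist if no two dependent subsets are skew. The induction is modelled on Hansen's \cite{Ha}, which gives a hyperplane with all but one of its points in a flat of codimension two.
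\item[ii)] A computation with a Bezoutian shows that the Veronese image of the plane has no two skew dependent subsets. This gives Theorem \ref{M1}.
\item[iii)] To count curves, we project to a plane from $N-2$ points, as in \cite{WW}, \cite{BVZ} and \cite{Hu}. We choose the centre so that only a small fraction of the points collide.
\item[iv)] If the projections span few ordinary lines, an argument of Green and Tao \cite{GT} places them locally on cubics. Comparing degrees, we see that this can only happen when almost all of $A$ lies on a curve of degree at most three. In that case we count directly.
\end{enumerate}

Section 2 contains notation and auxiliary facts. Section 3 carries out i) and ii); it uses nothing from Section 2 beyond Remark \ref{basic}. Section 4 deals with planar sets spanning few ordinary lines. Sections 5 and 6 treat sets which are, respectively, close to and far from curves of bounded degree. The three theorems are deduced in Section 7.

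\section{Preliminaries}
Let $P_e$ be the space of polynomials of degree at most $e$ in two variables, with $P_e=0$ if $e<0$. Let $P_e(B)$ be the subspace of those vanishing on $B$. The \emph{Veronese map} sends a point $a$ to the evaluation functional $\psi_e(a)\in P_e^*$. We write $\spn{X}$ for the linear span of $X$.

An \emph{$e$-relation} on a finite set $B$ is a function $\mu$ on $B$ such that $\mu[f]:=\sum_{b}\mu(b)f(b)$ vanishes for all $f\in P_e$. The set $B$ is \emph{$e$-independent} if it has no nonzero $e$-relation, and it is an \emph{$e$-basis} if moreover $|B|=\dim P_e$. A set $A$ lies on no curve of degree $d$ if and only if $P_d(A)=0$. The next facts are elementary.

\begin{rem}\label{basic}
Let $A\subseteq \R^2$ be finite with $P_d(A)=0$.
\begin{enumerate}
\item[i)] Any $d+1$ points are $d$-independent.
\item[ii)] The map $C\mapsto C\cap A$ is a bijection from $\Oc_d(A)$ to the family of $d$-independent $N$-subsets $B\subseteq A$ such that $\spn{\psi_d(B)}$ contains no other point of $\psi_d(A)$.
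\item[iii)] Let $C$ be the curve of a squarefree real polynomial $f$ of degree $e$. The space $P_d|_C:=P_d/fP_{d-e}$ has dimension
\[
h(e):=\sum_{t=0}^d\min\{t+1,e\}\leq de+1.
\]
The set $A\sm C$ contains a $(d-e)$-basis, and for each such basis $B_0$ the restriction $P_d(B_0)\to P_d|_C$ is an isomorphism.
\end{enumerate}
\end{rem}

Outside Section 3, auxiliary curves are reduced complex projective curves, and \emph{bounded} means bounded independently of $A$. We use freely that images, preimages, singular loci and other constructible sets defined from data of bounded degree have bounded degree, and so have bounded size when they are finite. We also use the Schwartz--Zippel bound: if $X_1,\dots,X_j$ are sets of at most $n$ points on irreducible curves $C_1,\dots,C_j$ of bounded degree, then a proper subvariety of $\prod C_i$ of bounded degree has $O(n^{j-1})$ points in $\prod X_i$.

For a $d$-independent set $B$, let $\varphi_B:\Pro^2\dashrightarrow\Pro^{N-|B|}$ be the map given by $P_d(B)$. Thus $\varphi_{B\cup\{b\}}$ is $\varphi_B$ followed by the projection from $\varphi_B(b)$. A map is \emph{birational on a curve}, possibly a reducible one, if it is injective outside a finite subset of the curve. Suppose that the base scheme of $P_d(B)$ is the reduced set $B$, that $\varphi_B$ is birational on $C$, and that $C$ is smooth at the points of $B\cap C$. Then
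\begin{equation}\label{deg}
\deg\varphi_B(C)=d\deg C-|B\cap C|.
\end{equation}

\begin{lem}\label{B0}
Let $e\geq1$ and $B_0$ be a $(d-e)$-basis. Then the base scheme of $P_d(B_0)$ is $B_0$. If $\varphi_{B_0}(a)=\varphi_{B_0}(a')$ for distinct $a,a'\in\C^2\sm B_0$, then the line $aa'$ contains $d$ points of $B_0$, and so $\varphi_{B_0}$ contracts it to a point.
\end{lem}
\begin{proof}
The first claim is trivial if $B_0=\emptyset$. Otherwise let $\ell_b\in P_{d-e}$ be the Lagrange polynomials of $B_0$. The products $\ell_bg$ with $g\in P_e(\{b\})$ cut out $B_0$.

For the second claim, let $\mu\neq0$ be a $d$-relation on $B_0\cup\{a,a'\}$ and $\ell$ be an equation of $aa'$. Then $\ell\mu$ is a $(d-1)$-relation supported on $B_0$, so it is zero. Hence the support of $\mu$, which has at least $d+2$ points, lies on $aa'$.
\end{proof}

We need a form of the classical trisecant lemma.

\begin{lem}\label{tri}
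Let $X\subseteq\Pro^s$ be a curve, $X_0$ be one of its components and $W$ be an irreducible curve or surface, all of bounded degree. Assume that $X_0\cup W$ lies in no plane. Then, for all $u\in W$ outside a proper subvariety of bounded degree, the line joining $u$ to a generic point $x\in X_0$ meets $X$ only in $\{x,u\}$.
\end{lem}
\begin{proof}
Otherwise the bad points $u$ are dense in $W$. Replacing $W$ by a suitable curve in it, we may assume that $W$ is a curve. For generic $(x,u)\in X_0\times W$, the line $xu$ has a third point $y\in X$. Since $\dim X=1$, we can move $(x,u)$ keeping $y$ fixed. Differentiating the linear relation between $x$, $u$ and $y$, we see that the tangent lines $T_xX_0$ and $T_uW$ are coplanar.

If $X_0$ and $W$ are both lines, this is a contradiction. Suppose that $X_0$ is not a line, the other case being symmetric. The projection from $T_uW$ has zero differential on $X_0$, so $X_0$ lies in a plane containing $T_uW$. This plane does not depend on $u$, and hence it contains $W$, a contradiction.
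\end{proof}

Let $d\geq3$. A set of at most $N$ points of $\C^2$ is \emph{general} if it is $d$-independent and has the following two properties:
\begin{enumerate}
\item[$\bullet$] for $e<d$, no curve of degree $e$ has more than $e(e+3)/2$ of its points;
\item[$\bullet$] each subset $B$ with $|B|\leq N-2$ is the base scheme of $P_d(B)$.
\end{enumerate}
These conditions hold on a dense Zariski open set of tuples. For the second one, this is because two generic curves of degree $d$ meet transversally in $d^2$ points, any $N-1$ of which are $d$-independent by the general position theorem \cite[Ch. III.1]{ACGH}.

\begin{lem}\label{gen}
Let $d\geq3$ and $B$ be general. If $|B|=N-1$, then every nonzero element of $P_d(B)$ is irreducible of degree $d$. If $|B|=N-2$, then no pencil in $P_d(B)$ has a fixed component, so the fibres of $\varphi_B$ have at most $d^2$ points.
\end{lem}
\begin{proof}
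Two curves of degrees $e$ and $d-e$ contain together at most $N-e(d-e)\leq N-2$ points of $B$. If the second curve moves in a pencil, then it can be made to pass through one more point of $B$, so the bound drops to $N-3$.
\end{proof}

Finally, we recall three known results.

\begin{thm}\label{tools}
\begin{enumerate}
\item[i)] A set of $n$ points in the real plane, at most half of them on any line, spans $\Omega(n^2)$ lines.
\item[ii)] For $n$ points in $\R^2$ and $s\geq1$, there is a nonzero $p\in P_s$ such that $\{p\neq0\}$ has $O(s^2)$ connected components, each with $O(n/s^2)$ of the points.
\item[iii)] If $Y\subseteq\C^4$ is a variety of dimension $2$ and bounded degree, and $p$ is a real polynomial of degree $s\geq1$, then $Y\cap\R^4\cap\{p\neq0\}$ has $O(s^2)$ connected components.
\end{enumerate}
\end{thm}
\begin{proof} See \cite{Be}, \cite[Thm. 4.1]{GK} and \cite[Thm. A.2]{ST}, respectively. \end{proof}

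\section{Linked sets}
Let $E$ be a finite set of nonzero vectors spanning a real vector space $V\neq0$. We call $E$ \emph{linked} if $\spn{X}\cap\spn{X'}\neq0$ for any two linearly dependent subsets $X,X'\subseteq E$. Subsets of linked sets are linked. We also use the following terms.
\begin{enumerate}
\item[$\bullet$] A nonzero linear form $f$ on $V$ is \emph{connecting} if $E\cap\ker f$ spans $\ker f$. It is \emph{ordinary} if $E\cap\ker f$ is a basis of $\ker f$.
\item[$\bullet$] A vector $q$ is \emph{generic} if no connecting form vanishes at it. Its \emph{cell} is the set of $y\in V$ such that $f(y)f(q)\geq0$ for all connecting $f$.
\item[$\bullet$] A vector $y$ is \emph{admissible} if $\spn X\cap\spn{X'}\neq0$ whenever $X,X'\subseteq E$, $y\in\spn X$ and $X'$ is dependent.
\end{enumerate}

\begin{lem}\label{ind}
Let $E$ be linked and dependent, $q$ be generic and $Y$ be a finite set of admissible vectors in the cell of $q$. Then some ordinary form vanishes at no point of $Y$.
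\end{lem}
\begin{proof}
We use induction on $\dim V$.

\emph{Step 1: some connecting form is positive on $Y\cup\{q\}$.} Take a spanning set $S\subseteq E$ with $\dim V+1$ elements. Up to a scalar, it has a unique relation $\sum_{x\in Z}c_xx=0$, where $Z\subseteq S$, $|Z|\geq2$ and all $c_x\neq0$. For distinct $x,x'\in Z$, the formula
\[
f_{x,x'}\Big(\sum_{s\in S}\lambda_ss\Big):=\frac{\lambda_x}{c_x}-\frac{\lambda_{x'}}{c_{x'}}
\]
defines a form with kernel $\spn{S\sm\{x,x'\}}$, so this form is connecting. As $q$ is generic, we can order $Z=\{x_1,\dots,x_k\}$ so that $f_{x_i,x_{i+1}}(q)>0$ for all $i$. These $k-1$ forms are nonnegative on $Y$, and their sum is $f_0:=f_{x_1,x_k}$. If $f_0(y)=0$ with $y\in Y$, then they all vanish at $y$, and so $y\in\spn{S\sm Z}$. Since $\spn{S\sm Z}\cap\spn Z=0$, this contradicts the admissibility of $y$. Thus $f_0$ is as required.

\emph{Step 2: a minimal form.} Fix $p\in E$ with $f_0(p)\neq0$. Among the connecting forms $f$ such that
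\begin{equation}\label{cond}
f(q)=1,\qquad f>0\text{ on }Y,\qquad f(p)\neq0,
\end{equation}
choose one with $|f(p)|$ minimal. If $f$ is ordinary we are done, and this covers the case $\dim V=1$. Otherwise $E':=E\cap\ker f$ is a linked dependent set spanning $V':=\ker f$.

Let $\pi:V\to V'$ be the projection with kernel $\spn p$. If $g'$ is connecting for $E'$, then $g'\circ\pi$ is connecting for $E$. Therefore $\pi(q)$ is generic for $E'$, and its cell $\sigma$ contains $\pi(Y)$.

For $x\in E\sm(E'\cup\{p\})$, choose $\bar x\in\{x,-x\}$ with $f(\bar x)>0$. We claim that $\pi(\bar x)\in\sigma$. If not, there is $g=g'\circ\pi$ as above with $g(q)=1$ and $g(\bar x)<0$. Then $f_t:=(1-t)f+tg$ vanishes at $x$ for some $t\in(0,1)$. It also vanishes on $E'\cap\ker g'$, which spans a hyperplane of $V'$. Since $x\notin V'$, the form $f_t$ is connecting. It satisfies \eqref{cond} and $f_t(p)=(1-t)f(p)$, contradicting the choice of $f$.

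\emph{Step 3: the induction.} Let $Y'\subseteq\sigma$ consist of $\pi(Y)$ and all the vectors $\pi(\bar x)$. We check that they are admissible for $E'$. Let $X,X'\subseteq E'$ with $X'$ dependent. If $\pi(y)\in\spn X$ with $y\in Y$, then $y\in\spn{X\cup\{p\}}$. If $\pi(\bar x)\in\spn X$, then $X\cup\{p,x\}$ is a dependent subset of $E$ with span $\spn{X\cup\{p\}}$. In both cases $\spn{X\cup\{p\}}\cap\spn{X'}\neq0$, because $y$ is admissible or because $E$ is linked. As $p\notin V'$, this intersection equals $\spn X\cap\spn{X'}$.

By induction, some ordinary form $g'$ for $E'$ vanishes nowhere on $Y'$. Then $g:=g'\circ\pi$ vanishes nowhere on $Y$, and $E\cap\ker g=(E'\cap\ker g')\cup\{p\}$ is a basis of $\ker g$.
\end{proof}

\begin{lem}\label{linked}
For every finite $A\subseteq\R^2$, the set $\psi_d(A)$ is linked.
\end{lem}
\begin{proof}
Suppose that $X_1,X_2\subseteq A$ are $d$-dependent and $\spn{\psi_d(X_1)}\cap\spn{\psi_d(X_2)}=0$. Then $X_1\cap X_2=\emptyset$. We may assume that each $X_i$ is minimal, so it has a $d$-relation $\mu_i$ which is unique up to a scalar and has support $X_i$. Every $d$-relation on $X:=X_1\cup X_2$ is a combination of $\mu_1$ and $\mu_2$.

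Put $m:=d+1$. We claim that $X$ is $m$-independent. Let $\nu=\alpha_1\mu_1+\alpha_2\mu_2$ be an $m$-relation. For each $\ell\in P_1$, the function $\ell\nu$ is a $d$-relation. So if $\alpha_i\neq0$, then every $\ell$ is constant on $X_i$, which is absurd.

In particular, $\mu_i$ does not annihilate all the forms of degree $m$. These are spanned by the powers of linear forms, so $\mu_i[u^m]$ is a nonzero polynomial function of the linear form $u$. Choose $u$ with $\mu_1[u^m]\mu_2[u^m]\neq0$. For a linear form $v$ close to $u$ and not proportional to it,
\begin{equation}\label{nonzero}
\sum_{i+j=m}\mu_1[u^iv^j]\,\mu_2[u^jv^i]\neq0.
\end{equation}
We use $(u,v)$ as coordinates. Since $X$ is $m$-independent, there are $f\in u^{m+1}+P_m$ and $g\in v^{m+1}+P_m$ which vanish on $X$. Write
\begin{align*}
f(u,v)-f(u',v')&=(u-u')f_1+(v-v')f_2,\\
g(u,v)-g(u',v')&=(u-u')g_1+(v-v')g_2,
\end{align*}
where $f_1-\sum_{i=0}^mu^iu'^{\,m-i}$, $f_2$, $g_1$ and $g_2-\sum_{j=0}^mv^jv'^{\,m-j}$ are polynomials in $u,v,u',v'$ of degree less than $m$. On $X_1\times X_2$ the left-hand sides vanish, while $(u-u',v-v')\neq(0,0)$. Hence
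\[
\Delta:=f_1g_2-f_2g_1=\sum_{i,j=0}^mu^iv^ju'^{\,m-i}v'^{\,m-j}+(\text{terms of degree}<2m)
\]
vanishes on $X_1\times X_2$. Apply $\mu_1$ to $\Delta$ in the variables $(u,v)$, and $\mu_2$ in the variables $(u',v')$. The result is $0$. On the other hand, this operation kills every monomial of degree less than $m$ in either pair of variables, so the result is the sum in \eqref{nonzero}. This is a contradiction.
\end{proof}

\section{From curves to lines and cubics}
Let $S$ be a noncollinear set of at most $n$ points in the real projective plane, and let $t_j=t_j(S)$ be the number of lines with exactly $j$ of its points. A \emph{flag} is a pair $(z,L)$, where $L$ is a line spanned by $S$ and $z\in S\cap L$. The flags at a given point are cyclically ordered.

The sets $S$ that we need arise as follows. Let $|A|=n$ and $P_d(A)=0$. Let $B\subseteq A$ be a $d$-independent set of $N-2$ points such that $\varphi_B$ is defined on $A\sm B$. Put $S_B:=\varphi_B(A\sm B)$, and let $m(B)$ be the number of points of $S_B$ with more than one preimage in $A$. By Remark \ref{basic}.ii,
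\begin{equation}\label{lift}
|\{C\in\Oc_d(A):B\subseteq C\}|\geq t_2(S_B)-n\,m(B).
\end{equation}
Each ordinary curve contains at most $\binom N2$ such sets $B$.

The next lemma is the argument of \cite[Secs. 3--5]{GT}, in the form that we need.

\begin{lem}\label{grid}
Let $K\geq2$ and $|S|>4K+9$. One can declare some of the spanned lines \emph{regular}, and attach a cubic $G(L)$ to each regular line $L$, so that the following holds.
\begin{enumerate}
\item[i)] Regular lines have three points of $S$, and only $O_K(t_2)$ flags have an irregular line.
\item[ii)] If $L$ is regular and the flags $(z,L)$ and $(z,L')$ are at most $K$ steps apart, then $S\cap L'\subseteq G(L)$. If $L'$ is also regular, then $G(L')=G(L)$.
\end{enumerate}
\end{lem}
\begin{proof}
The spanned lines are the vertices of the arrangement dual to $S$. If $p_j$ is the number of its faces with $j$ sides, Euler's formula gives Melchior's identity
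\[
t_2=3+\sum_{j\geq4}(j-3)(t_j+p_j).
\]
Call a vertex flat if it lies on exactly three lines and its six faces are triangles. By the identity, the degrees of the other vertices add up to $O(t_2)$. Call a vertex regular if all the vertices at distance at most $5K$ from it in the graph of the arrangement are flat. Since flat vertices have degree six, i) follows.

Near a regular vertex $L$, the arrangement is the image of a triangular lattice under a local isomorphism. This gives points $x_i,y_j,z_k\in S$, for $|i|,|j|,|k|\leq K+2$, such that $x_i,y_j,z_k$ are collinear when $i+j+k=0$, and $S\cap L=\{x_0,y_0,z_0\}$. These points are distinct. Indeed, two dual lines from different families cross at a flat vertex. If two from the same family coincided, then a line of another family would close up after at most $2K+4$ flat vertices, giving $|S|\leq4K+9$.

For $i+j+k=0$, the nine points $x_{i+r},y_{j+r},z_{k+r}$ with $|r|\leq1$ are the intersection of two triples of lines. By Chasles' theorem, a cubic through eight of them contains the ninth. The cubics through the nine points of $(0,0,0)$ form a pencil; let $G(L)$ be its unique member through $x_2$. Using in turn $(1,-1,0)$, $(0,-1,1)$, $(-1,0,1)$, $(-1,1,0)$ and $(0,1,-1)$, we see that $G(L)$ contains all the points with indices in $[-2,2]$. Using $(r,-1,1-r)$ and the symmetric triples for $r=2,\dots,K+1$, we see that it contains all the points. This and the uniqueness of $G(L')$ give ii).
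\end{proof}

\begin{rem}\label{window}
If a set of flags has $O(1)$ members among any $K$ consecutive flags at the same point, then it has $O(n^2/K+n)$ members.
\end{rem}

\begin{lem}\label{planar}
For all $\delta>0$ and $k$ there is $c>0$ with the following property for large $n$. Let $\gamma,\gamma'$ be irreducible curves, possibly equal, of degrees between $2$ and $k$, each with at least $\delta n$ points of $S$. Assume that
\begin{enumerate}
\item[i)] $\deg(\gamma\cup\gamma')\geq4$, or
\item[ii)] $\deg\gamma=3$ and $|S\sm\gamma|\geq\delta n$.
\end{enumerate}
Then $t_2(S)\geq cn^2$.
\end{lem}
\begin{proof}
Call a regular line $L$ bad for $\gamma$ if it has a point $x\in S\cap\gamma$ but $\gamma\nsubseteq G(L)$. Let $z\neq x$ be another point of $S\cap L$. The regular lines among $K$ consecutive lines through $z$ share their cubic. If this cubic does not contain $\gamma$, then it meets $\gamma$ in at most $3k$ points. By Remark \ref{window}, $O_k(n^2/K+n)$ lines are bad for $\gamma$, and the same holds for $\gamma'$.

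Put $S':=S\cap\gamma'$ in case i), and $S':=S\sm\gamma$ in case ii). There are at least $\delta n(\delta n-1)/k$ flags $(z,L)$ such that $z\in S'$ and $L$ meets $S\cap\gamma$. Choose $K$ large and then $c$ small. If $t_2<cn^2$, then one of these lines is regular and is bad for neither curve. Its cubic contains $\gamma\cup\gamma'$ in case i), and $\gamma\cup\{z\}$ in case ii). Both are impossible.
\end{proof}

\section{Sets close to a curve}
In this section and the next one, $A\subseteq\R^2$, $|A|=n$ and $P_d(A)=0$. If $C$ and $B_0$ are as in Remark \ref{basic}.iii, we identify $P_d(B_0)$ with $P_d|_C$ and call its elements \emph{sections}. By Lemma \ref{B0},
\begin{equation}\label{hyp}
\text{the sections vanishing at a given }a\in A\sm(C\cup B_0)\text{ form a hyperplane.}
\end{equation}

\begin{lem}\label{conic}
Let $d\geq2$ and $C$ be a curve of degree $e\leq2$ with real components $C_i$. Let $k:=|A\sm C|$ and $B_0\subseteq A\sm C$ be a $(d-e)$-basis. Then at least
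\[
\prod_i\binom{|A\cap C_i|}{d\deg C_i}-O_d(kn^{de-1})
\]
ordinary curves meet $A\sm C$ exactly in $B_0$.
\end{lem}
\begin{proof}
Choose $d\deg C_i$ smooth points of $C$ in each $A\cap C_i$. Up to a scalar, a unique section vanishes at them, and it has no other zero on $C$. A generic section arises in this way from points of $C$. So, by \eqref{hyp} and the Schwartz--Zippel bound, each $a\in A\sm(C\cup B_0)$ is a zero of the section for only $O(n^{de-1})$ choices. The other choices give ordinary curves, since $|B_0|+de=N$.
\end{proof}

From here to the end of Section 6, $d\geq3$ and $A$ runs through a sequence of sets with $n\to\infty$. Curves and subsets may vary with $A$, and we pass to subsequences freely. A curve is \emph{heavy} if it is irreducible, has bounded degree and contains $\Omega(n)$ points of $A$; such a curve is real. A subset of $A$ is \emph{thin} if for each $\eps>0$ some curve of bounded degree contains all but $\eps n$ of its points. It is \emph{diffuse} if every curve of bounded degree contains $o(n)$ of its points.

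\begin{lem}\label{cubic}
Assume that all but $o(n)$ points of $A$ lie on a cubic $C$ whose components are heavy. Then $|\Oc_d(A)|=\Omega(n^{3d-2})$ along a subsequence.
\end{lem}
\begin{proof}
Fix a $(d-3)$-basis $B_0\subseteq A\sm C$, so $|B_0|+3d-1=N$. Assign $d\deg C_i$ of the positions $1,\dots,3d$ to each component $C_i$, giving the first three to $C_1$. We consider tuples of smooth points of $C$ with each entry on its assigned component. Such a tuple is \emph{complete} if its sum is the divisor of a section. By the group law on a reduced cubic, completeness depends only on the linear equivalence class of the sum, and any $3d-1$ entries have a unique completion. They also determine the section up to a scalar. We have two cases.

$\bullet$ For some position, a positive proportion of the choices in $A$ of the other entries have their completion outside $A$. This gives $\Omega(n^{3d-1})$ curves through $B_0$, each determined by its $3d-1$ points in $A\cap C$. By \eqref{hyp}, each of the $o(n)$ points of $A\sm(C\cup B_0)$ lies on $O(n^{3d-2})$ of them. The remaining ones are ordinary.

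$\bullet$ For each position, almost all the choices in $A$ of the other entries are completed in $A$. Then any $3d-1$ entries of a random complete tuple $(a,b,R)$ in $A$ are uniformly distributed, up to $o(1)$ in total variation. Pick $s\in A\cap C_1$ independently. With probability $1-o(1)$, there is $s'\in A\cap C_1$ such that $(s,s',R)$ is complete. Thus for almost all $(a,b,s)\in(A\cap C_1)^3$ there is $s'\in A\cap C_1$ with $a+b\sim s+s'$.

The map $(a,b,s)\mapsto(a,s,s')$ is injective, so its image contains almost all triples. Let $T$ stand for the entries in positions $4,\dots,3d-1$. For almost all $(a,b,s,T)$ in $A$, the tuple $(a,s,s',T)$ is then completed by some $c\in A$. Hence, for almost all $(a,b,T)$ in $A$, there is a complete tuple $(a,a,b,T,c)$ with $c\in A$.

Only $O(n^{3d-3})$ of these tuples have a further repeated entry, since such a repetition makes one entry of $(b,T)$ a function of the other entries of $(a,b,T)$. We get $\Omega(n^{3d-2})$ curves through $B_0$, each determined by its $3d-1$ points in $A\cap C$.

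The sections with a double zero at a smooth point $a\in C_1$ form a subspace of codimension two, whose generic member comes from a tuple $(a,a,b,T,c)$ of points of $C$. For two different points $a$, these subspaces span all the sections, because $d\geq3$. So our irreducible family of sections lies in no hyperplane. By \eqref{hyp}, each point of $A\sm(C\cup B_0)$ lies on $O(n^{3d-3})$ of our curves. The remaining ones are ordinary.
\end{proof}

\begin{lem}\label{thin}
Assume that $A$ is thin and that there are distinct heavy curves whose degrees add up to at least $4$. Then $|\Oc_d(A)|=\Omega(n^{2d})$.
\end{lem}
\begin{proof}
Take heavy curves $C_1,\dots,C_j$ with degrees $e_i$ and partial sums $\sigma_i:=e_1+\dots+e_i$ such that $\sigma_{j-1}\leq3<\sigma_j$. Let $\eps>0$ be small in terms of their degrees and of the proportions of $A$ that they contain. Let $G\supseteq\bigcup C_i$ be a curve of bounded degree with $|A\sm G|\leq\eps n$.

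First we build a $(d-e_1)$-basis $B_0\subseteq A\sm C_1$. For $2\leq i\leq j$, take points of $A$ which lie on $C_i$ and on no other $C_l$, and whose evaluations form a basis of the dual of $P_{d-\sigma_{i-1}}|_{C_i}$. Then add a $(d-\sigma_j)$-basis contained in $A\sm\bigcup C_i$. The resulting set has the right size. A polynomial in $P_{d-e_1}$ vanishing on it is divisible in turn by the equations of $C_2,\dots,C_j$, and then it is zero. If $j\geq2$, there are $\Omega(n^{h(\sigma_2)-h(e_1)})$ choices of $B_0\cap C_2$, and
\begin{equation}\label{Cj}
de_j-|B_0\cap C_j|\geq de_j-\big((d-\sigma_{j-1})e_j+1\big)=\sigma_{j-1}e_j-1\geq2.
\end{equation}

Let $G'$ be obtained from $G$ by removing the lines with $d$ points of $B_0$. It contains $C_1$ and $C_j$. By Lemma \ref{B0}, $\varphi_{B_0}$ contracts the removed lines and is birational on $G'$. By Remark \ref{basic}.iii, $\varphi_{B_0}(C_1)$ spans $\Pro^{h(e_1)-1}$.

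Now we add $h(e_1)-3$ points $b\in A\cap C_1$ to $B_0$, one at a time. If $\varphi$ is the current map, we require that:
\begin{enumerate}
\item[$\bullet$] $\varphi(b)$ is a smooth point of the curve $\varphi(G')$, and it is not the image of a removed line or of another point of $A$;
\item[$\bullet$] the projection from $\varphi(b)$ is birational on $\varphi(G')$.
\end{enumerate}
Since $\varphi$ is birational on $G'$, the first condition excludes at most $\eps n+O_\eps(1)$ points. The second one excludes $O_\eps(1)$ points, by Lemma \ref{tri} with $W=\varphi(C_1)$. So there are $\Omega(n)$ choices at each step. As $h$ is nondecreasing and $h(2)=2d+1$, we obtain $\Omega(n^{2d-2})$ sets $B$ of size $N-2$.

For each of them, $\varphi_B$ is defined on $A\sm B$, it is birational on $G'$, and $m(B)\leq\eps n+O_\eps(1)$. Each projection lowers the degree of the image of $C_1$ by one and preserves the degrees of the other components. Hence
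\[
\deg\varphi_B(C_1)=de_1-h(e_1)+3=2+\sum_{t=1}^d\max\{e_1-t-1,0\}.
\]
This is at least $2$, and it is at least $5$ if $j=1$. If $j\geq2$, then $\deg\varphi_B(C_j)\geq2$ by \eqref{deg} and \eqref{Cj}. Lemma \ref{planar}.i gives $t_2(S_B)\geq cn^2$ with $c$ independent of $\eps$. Taking $\eps<c/2$, we conclude by \eqref{lift}.
\end{proof}

\section{Diffuse sets}
If $D$ is diffuse, induction on $j$ shows that a proper subvariety of $(\C^2)^j$ of bounded degree has $o(n^j)$ points in $D^j$. In particular, for $j\leq N$, only $o(n^j)$ of the $j$-subsets of $D$ are not general.

Let $B$ be general with $|B|=N-2$. A \emph{$B$-pair} is a pair $(a,a')$ of distinct points of $\C^2\sm B$ with $\varphi_B(a)=\varphi_B(a')$. We show first that a few $B$-pairs pin down part of $B$.

\begin{lem}\label{rigid}
Put $k:=3$ if $d=3$, and $k:=2$ if $d\geq4$. For $(B,a_1,\dots,a_k)$ in a dense Zariski open set, and for any $B$-pairs $(a_j,a_j')$, there are $b_1,\dots,b_k\in B$ with the following property. When all the other points are kept fixed, $(b_1,\dots,b_k)$ is an isolated solution of the conditions
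\[
B\cup\{a_j,a_j'\}\text{ is $d$-dependent}\qquad(1\leq j\leq k).
\]
\end{lem}
\begin{proof}
The property is constructible, so it is enough to prove it for general $B$ and generic $a_1,\dots,a_k$. Let $F:\C^2\to\C^3$ be given by a basis of $P_d(B)$, and put $x_j:=F(a_j)$. For $b\in B$, the differential $dF_b$ is injective, and its image is the kernel of the linear form
\[
\beta_b(x):=\det(\partial_1F(b),\partial_2F(b),x).
\]

The set $B\cup\{a_j,a_j'\}$ has a $d$-relation $\mu_j$, unique up to a scalar. It vanishes nowhere on this set, because $B\cup\{a_j\}$ is general. The pencil $\{\ell\circ F:\ell(x_j)=0\}$, where $\ell$ is a linear form, has $d^2$ distinct affine base points. Let $J$ be the Jacobian of two of its generators, scaled so that $J(b)=\beta_b(x_j)$ on $B$. By the Euler--Jacobi formula \cite[Ch. 5.2]{GH}, $g/J$ is a $d$-relation on the base points for each $g\in P_{d-3}$. These are all the $d$-relations, since $d^2-(N-1)=\dim P_{d-3}$. Hence
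\[
\mu_j(b)=g_j(b)/\beta_b(x_j)\qquad(b\in B),
\]
where $g_j\in P_{d-3}$ vanishes at all the points of the fibre of $\varphi_B$ through $a_j$ other than $a_j$ and $a_j'$.

Consider a first order motion $v_i$ of the points $b_i$ which preserves the dependencies, and put $w_i:=dF_{b_i}(v_i)$. Pairing with $\mu_j$ and with the members of the $j$-th pencil, we get
\begin{equation}\label{tangent}
\beta_{b_i}(w_i)=0,\qquad \sum_{i=1}^k\mu_j(b_i)w_i=\lambda_jx_j
\end{equation}
for some scalars $\lambda_j$. It suffices to choose the $b_i$ so that \eqref{tangent} forces all $w_i=0$.

$\bullet$ Let $d\geq4$. The function $\mu_1/\mu_2$ is not constant on $B$, as otherwise the four points $a_j,a_j'$ would be $d$-dependent. The function $g_1/g_2$ is not constant on $B$ either. Otherwise $g_1$ and $g_2$ would be proportional, since $P_{d-3}(B)=0$. But $g_2$ has a zero in the fibre through $a_2$, which has $d^2-N+2\geq4$ points, whereas $g_1$ has none there because $a_2$ is generic.

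Two nonconstant functions on a set both separate some pair of its elements; let $b_1,b_2$ be such a pair. Since $\mu_1/\mu_2$ separates them, we can solve the second part of \eqref{tangent} for $w_1,w_2$. The first part then becomes
\begin{align*}
\mu_2(b_2)\beta_{b_1}(x_1)\lambda_1&=\mu_1(b_2)\beta_{b_1}(x_2)\lambda_2,\\
\mu_2(b_1)\beta_{b_2}(x_1)\lambda_1&=\mu_1(b_1)\beta_{b_2}(x_2)\lambda_2.
\end{align*}
The determinant of this system is $\pm(g_1(b_1)g_2(b_2)-g_1(b_2)g_2(b_1))\neq0$. So $\lambda_1=\lambda_2=0$ and $w_1=w_2=0$.

$\bullet$ Let $d=3$, so that we can take $g_j=1$. The forms $\beta_b$ have no common zero $x\neq0$. Otherwise two cubics of the pencil attached to $x$ would meet with multiplicity at least two at seven points, contradicting Lemma \ref{gen} and B\'ezout's theorem. Choose $b_1,b_2,b_3$ with independent forms $\beta_{b_i}$, and use these forms as coordinates on $\C^3$.

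Let $X$ be the matrix with columns $x_j$, and let $M_{ij}:=1/X_{ij}$. By \eqref{tangent}, the matrix with columns $w_i$ has zero diagonal and equals $X\operatorname{diag}(\lambda_j)M^{-1}$. So $(\lambda_j)$ lies in the kernel of the matrix $M'$ with entries $\operatorname{cof}_{ij}(M)/M_{ij}$. Now $M$ is generic up to scaling its columns, and both matrices are invertible in the example
\[
M=\begin{pmatrix}1&1&1\\1&2&3\\1&3&2\end{pmatrix},\qquad
M'=\begin{pmatrix}-5&1&1\\1&1/2&-2/3\\1&-2/3&1/2\end{pmatrix},
\]
where the determinants are $-3$ and $-49/36$. Therefore all the $\lambda_j$ and $w_i$ vanish.
\end{proof}

For $d=3$, the next lemma is related to the work of Bays, Dobrowolski and Zou \cite{BDZ} on collinear triples in cubic surfaces.

\begin{lem}\label{pairs}
Let $D\subseteq A$ be diffuse. There are $o(n^{N-1})$ triples $(B,a,a')$ in which $B$ is a general $(N-2)$-subset of $D$ and $(a,a')\in D^2$ is a $B$-pair.
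\end{lem}
\begin{proof}
Fix $s$, and apply Theorem \ref{tools}.ii to $D$ to get a polynomial $p$ and its cells. For each $B$, only $o(n)$ of the $B$-pairs in $D^2$ have a point on $\{p=0\}$. Let $r(B)$ be the number of the others. They lie on the variety $\{F(a)\wedge F(a')=0\}$, which has dimension $2$ by Lemma \ref{gen}. By Theorem \ref{tools}.iii applied to $p(a)p(a')$, they lie in $O(s^2)$ products of two cells.

With $k$ as in Lemma \ref{rigid}, we count the configurations formed by $B$ and a $k$-tuple of $B$-pairs in $D^2$ lying in the same product of cells. By H\"older's inequality, there are $\Omega(s^{2-2k}\sum_Br(B)^k)$ of them.

On the other hand, $o(n^{N-2+k})$ configurations fall outside the open set of Lemma \ref{rigid}. For the rest, there are $O(s^4(n/s^2)^{2k})$ choices of the pairs and $O(n^{N-2-k})$ choices of $B\sm\{b_1,\dots,b_k\}$. After that there are $O(1)$ choices of $b_1,\dots,b_k$, since a system of bounded degree has a bounded number of isolated solutions. Thus
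\[
\sum_Br(B)^k\leq\big(O(s^{2-2k})+o(1)\big)n^{N-2+k}.
\]
As $s$ is arbitrary, H\"older's inequality gives $\sum_Br(B)=o(n^{N-1})$.
\end{proof}

\begin{lem}\label{mixed}
Assume that $D\subseteq A$ is diffuse, $|D|=\Omega(n)$, $A\sm D$ is thin and there is a heavy curve $C$. Then $|\Oc_d(A)|=\Omega(n^N)$.
\end{lem}
\begin{proof}
Let $G\supseteq C$ be a curve of bounded degree containing all but $\eps n$ points of $A\sm D$. Choose the $N-2$ points of $B$ in $D$ one at a time, applying Lemma \ref{tri} with $W$ the closure of the current image of the plane. We find that almost every $B$ is general, is disjoint from $C$, and makes $\varphi_B$ birational on $G$.

The preimage of $\varphi_B(G)$ lies on a curve of bounded degree, so it has $o(n)$ points of $D$. Together with Lemma \ref{pairs}, this shows that $m(B)\leq\eps n+o(n)$ for almost all $B$. It also shows that $\Omega(n)$ points of $S_B$ are not on $\varphi_B(C)$. This curve has degree $d\deg C\geq3$ by \eqref{deg}. Lemma \ref{planar} gives $t_2(S_B)\geq cn^2$ with $c$ independent of $\eps$. Taking $\eps<c/2$, we conclude by \eqref{lift}.
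\end{proof}

\begin{lem}\label{diffuse}
If $A$ is diffuse, then $|\Oc_d(A)|$ is not $o(n^N)$.
\end{lem}
\begin{proof}
Suppose that it is. By Lemma \ref{pairs} and \eqref{lift}, almost every $(N-2)$-subset $B\subseteq A$ is general and satisfies $m(B)=o(n)$ and $t_2(S_B)=o(n^2)$. Call these sets good.

\emph{Step 1: curves with $N+1$ points.} Let $\Hc$ be the family of $(N+1)$-subsets $H\subseteq A$ such that all $N$-subsets of $H$ are general and $H=A\cap C_H$ for some curve $C_H$ of degree $d$. We claim that $|\Hc|=\Omega(n^N)$.

If $B$ is good, then each line has $o(n)$ points of $S_B$. By Theorem \ref{tools}.i and Lemma \ref{grid}.i, there are $\Omega(n^2)$ lines with exactly three points of $S_B$, each of which has a single preimage in $A$. So $A$ determines $\Omega(n^N)$ curves which meet it in a set $H$ of $N+1$ points. Only $o(n^N)$ of these sets have a $d$-independent $N$-subset which is not general. If any other one has a $d$-dependent $N$-subset, then this subset consists of a general set $B$ and a $B$-pair. By Lemma \ref{pairs}, this happens $o(n^N)$ times, and the claim follows.

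\emph{Step 2: windows.} Fix a large $K$. Let $H\in\Hc$, $Q=\{x,y,z\}\subseteq H$ and $B:=H\sm Q$. Then $C_H$ corresponds to a line $L$ spanned by $S_B$. After discarding $o(n^N)$ members of $\Hc$, the set $B$ is good and $L$ is regular for all $H$ and $Q$. Let $\Gamma_Q$ be the reduced curve obtained by substituting $\varphi_B$ in the equation of $G(L)$. It contains $Q$ and has degree at most $3d$.

Consider the curves of the pencil through $H\sm\{x,y\}$ which contain further points of $A$, and call these further points \emph{moving}. These curves are cyclically ordered. For every $z\in H\sm\{x,y\}$, they correspond in the same order to the flags at $\varphi_B(z)$. A \emph{window} is a set of $K$ consecutive curves. By Lemma \ref{grid}.ii, $\Gamma_{\{x,y,z\}}$ contains the moving points of all the curves within $K$ steps of $C_H$. Moreover, for fixed $z$, it is the same curve for all the members of $\Hc$ in a window.

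Summing Remark \ref{window} over $B$, we see that a property which fails for $O(1)$ members of each window fails for only $O(n^N/K)$ members of $\Hc$. The implied constants will depend only on $d$. So, for large $K$, we can impose finitely many such properties and keep $\Hc$ nonempty.

\emph{Step 3: a curve through each point.} We impose the following for all distinct $x,y,z\in H$, where $Q=\{x,y,z\}$.
\begin{enumerate}
\item[a)] The point $x$ is a smooth point of $\Gamma_Q$. We write $\gamma_{x,Q}$ for the component through it.
\item[b)] In the pencil through $H\sm\{x,y\}$, more than $9d^2$ moving points of the curves within $K$ steps of $C_H$ lie on $\gamma_{x,Q}$.
\end{enumerate}
Different curves of a window have different moving points. Hence a) fails $O(1)$ times in a window, as $\Gamma_Q$ has $O(1)$ singular points. Property b) fails at most $9d^2$ times for each component of $\Gamma_Q$.

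By b) and B\'ezout's theorem, $\gamma_{x,Q}$ is a component of $\Gamma_{\{x,y,z'\}}$ for every $z'\in H\sm\{x,y\}$. By a), it follows that $\gamma_x:=\gamma_{x,Q}$ does not depend on $Q$. By b), $\gamma_x$ has more than $N+1$ points of $A$, so
\begin{equation}\label{notCH}
\gamma_x\nsubseteq C_H.
\end{equation}
Applying a) to a triple which contains $x$ and $b$, we also get that
\begin{equation}\label{own}
\text{if }b\in H\cap\gamma_x,\text{ then }\gamma_x=\gamma_b\text{ and this curve is smooth at }b.
\end{equation}

\emph{Step 4: birationality.} For all distinct $x,y,z,w\in H$, with $B:=H\sm\{x,y,z\}$, we impose one more property.
\begin{enumerate}
\item[c)] Either $\gamma_x$ has degree $d$ and contains $B$, or a generic point of $\gamma_x$ shares its image under $\varphi_B$ with no other point of $\gamma_x\cup\gamma_y$.
\end{enumerate}
To justify it, put $\pi:=\varphi_{B\sm\{w\}}$, a map to $\Pro^3$. Let $a\in\{x,y,w\}$. Since $(B\sm\{w\})\cup\{a\}$ is general, the fibre of $\pi$ through $a$ is $\{a\}$. Being general is an open condition, so the same holds for a generic point of $\gamma_a$.

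If $\pi(\gamma_x\cup\gamma_w)$ lies in a plane, then a nonzero element of $P_d(B\cup\{x\})$ vanishes on $\gamma_x$. By Lemma \ref{gen}, the first alternative of c) holds. Otherwise we apply Lemma \ref{tri} with $X=\pi(\gamma_x\cup\gamma_y)$, $X_0=\pi(\gamma_x)$ and $W=\pi(\gamma_w)$. It gives the second alternative, unless $\pi(w)$ is one of $O(1)$ points determined by these three curves.

Now consider a window of the pencil through $H\sm\{z,w\}$. In it $\pi$, $x$ and $y$ are fixed, and so are $\Gamma_{\{x,z,w\}}$ and $\Gamma_{\{y,z,w\}}$. Hence $\gamma_x$ and $\gamma_y$ are fixed, and there are at most $3d$ options for $\gamma_w$. The points $\pi(w)$ are all different. So c) fails $O(1)$ times in the window, as needed.

\emph{Step 5: the contradiction.} Take $H\in\Hc$ satisfying a), b) and c). If three points of $H$ have the same curve $\gamma_x$, let $Q$ consist of three such points. Otherwise let $Q$ be any triple in $H$. Put $B:=H\sm Q$, $\gamma:=\bigcup_{x\in Q}\gamma_x$ and $e:=\deg\gamma$.

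Suppose that the first alternative of c) holds for some $x\in Q$. By \eqref{own}, all the points of $B$ have the same curve. By the choice of $Q$, we then have $\gamma_x\supseteq Q$. So $\gamma_x=C_H$, which contradicts \eqref{notCH}.

Therefore $\varphi_B$ is birational on $\gamma$. Its image lies on a cubic, so \eqref{deg} and \eqref{own} give $de-|B\cap\gamma|\leq3$, that is,
\[
|H\cap\gamma|\geq de.
\]
If $e>d$, this is false because $d(d+1)>N+1$. If $e<d$, it is false because $|H\cap\gamma|\leq e(e+3)/2<de$. If $e=d$, then $\gamma$ has at least $d^2\geq N$ points of $H$, so $\gamma=C_H$, which contradicts \eqref{notCH}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{M1}]
The set $E:=\psi_d(A)$ spans $P_d^*$. If it is independent, then it clearly has an ordinary form. If it is dependent, then it has one by Lemma \ref{linked} and Lemma \ref{ind}, applied with any generic $q$ and $Y=\emptyset$. By Remark \ref{basic}.ii, this form defines an ordinary curve.
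\end{proof}

\begin{proof}[Proof of Theorem \ref{M3}]
Consider any sequence of sets $A$ with $P_d(A)=0$ and $n=|A|\to\infty$. Let $\rho_k(A)$ be the largest proportion of $A$ on a curve of degree at most $k$. Passing to a subsequence, we may assume that $\rho_k(A)\to\rho_k$ for each $k$. Put $\rho:=\sup_k\rho_k$.

Let $k(n)\to\infty$ so slowly that both $\rho_{k(n)}(A)$ and $\rho_{2k(n)}(A)$ tend to $\rho$. Let $G$ be a curve attaining $\rho_{k(n)}(A)$, and put $D:=A\sm G$. Adding a curve of bounded degree to $G$ gains only $o(n)$ points, so $D$ is diffuse. Consequently, a curve attaining $\rho_k(A)$ misses only $(\rho-\rho_k+o(1))n$ points of $A\sm D$, so $A\sm D$ is thin. If $\rho=0$, then Lemma \ref{diffuse} applies. If $0<\rho<1$, then Lemma \ref{mixed} applies. Thus
\begin{equation}\label{rho}
|\Oc_d(A)|=o(n^N)\quad\text{implies}\quad\rho=1.
\end{equation}

If ii) is false, then for each $j$ there is a set $A$ with $\rho_j(A)\leq1-\eps$ and $|\Oc_d(A)|<n^N/j$. By Theorem \ref{M1}, $n\to\infty$. This sequence contradicts \eqref{rho}.

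If i) is false, we get in the same way a sequence with $\rho_1(A)\leq1-\eps$ and $|\Oc_d(A)|=o(n^{2d})$. Since $2d\leq N$, \eqref{rho} shows that $A$ is thin. We select heavy curves one at a time. As long as the selected curves miss more than $o(n)$ points, thinness provides a new heavy curve along a subsequence. So either their total degree reaches $4$, or all but $o(n)$ points lie on a curve of degree $e\leq3$ with heavy components. The first case contradicts Lemma \ref{thin}. In the second one, $e=1$ contradicts $\rho_1(A)\leq1-\eps$, $e=2$ contradicts Lemma \ref{conic}, and $e=3$ contradicts Lemma \ref{cubic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{M2}]
Let $\eps>0$ be small in terms of $d$, and let $n=|A|$ be large. Take a line $L$ with the largest number of points of $A$, and put $k:=|A\sm L|$. By Remark \ref{basic}.iii, $k\geq\binom{d+1}{2}$. We have three cases.

$\bullet$ If $k\geq\eps n$, then Theorem \ref{BVZ} for $d=2$, and Theorem \ref{M3}.i for $d\geq3$, give $|\Oc_d(A)|=\Omega(n^{2d})$. This exceeds $\binom nd$.

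$\bullet$ If $\binom{d+1}{2}<k<\eps n$, then $A\sm L$ contains at least two $(d-1)$-bases, since each of its points belongs to one. Lemma \ref{conic} gives
\[
|\Oc_d(A)|\geq2\binom{n-k}{d}-O_d(\eps n^d)>\binom nd.
\]

$\bullet$ If $k=\binom{d+1}{2}$, then $B_0:=A\sm L$ is a $(d-1)$-basis. An ordinary curve cannot contain $L$, so it has at most $d$ points on $L$. As $N=k+d$, it contains $B_0$ and exactly $d$ points of $A\cap L$. Conversely, by Remark \ref{basic}.iii, $B_0$ and any $d$ points of $A\cap L$ lie on a unique curve of degree $d$, and this curve has no other point on $L$. Hence $|\Oc_d(A)|=\binom{n-k}{d}$.
\end{proof}

\end{document}
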